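\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\xx}{\langle x\rangle}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Global dispersive decay for Benjamin--Ono]{Global dispersive decay of localized solutions for the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Benjamin--Ono equation with real data $u_0$ of any size such that $\langle x\rangle u_0\in L^2$. We prove that the solution, minus finitely many explicit solitons, decays at the linear rate $t^{-1/2}$ for all time, uniformly on bounded sets of data. The remainder scatters in $L^2$, and the rate is optimal. For small data there is at most one soliton, which proves a conjecture of Ifrim and Tataru.
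\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study real solutions of the Benjamin--Ono equation \cite{Ben,Ono}
\begin{equation}\label{bo}
\left\{
\begin{aligned}
& u_t=\partial_x\big(|D|u-u^2\big)\\
& u(0)=u_0
\end{aligned}
\right.
\end{equation}
on the line, where $D=-i\partial_x$. The data are localized but need not be small, and our aim is to describe the pointwise decay of the solution for all time.

Localized solutions of the linear equation decay like $t^{-1/2}$. There are two obstacles to such a bound for \eqref{bo}:
\begin{itemize}
\item[(i)] Solitons, which do not decay, and which can emerge from arbitrarily small data.
\item[(ii)] Criticality near the origin. For a wave whose amplitude and frequency are both $t^{-1/2}$, the nonlinearity is as strong as the dispersion, so perturbative arguments lose a logarithm of $t$.
\end{itemize}

Ifrim and Tataru \cite{IT} proved that if $\|\xx u_0\|_{L^2}\le\epsilon\ll1$, then linear decay holds up to time $e^{c/\epsilon}$. They conjectured that afterwards the solution either stays dispersive, or resolves into one soliton and a dispersive part. The question makes sense for data of any size.

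\medskip
\textbf{Question:} \emph{Once its solitons are removed, does a localized solution obey the linear decay bounds for all time?}
\medskip

Theorem~\ref{t:main} below answers this in the affirmative.

\subsection{The linear Benjamin--Ono flow}
For the linear equation
\begin{equation}\label{lin}
u_t=\partial_x|D|u,\qquad u(0)=u_0,
\end{equation}
waves of frequency $\xi$ travel with velocity $-2|\xi|$. Accordingly we divide the half-plane $t>0$ into three regions:
\begin{enumerate}
\item The hyperbolic region $H=\{x<-t^{1/2}\}$, which carries the oscillations.
\item The self-similar region $S=\{|x|\le t^{1/2}\}$, which carries the frequencies below $t^{-1/2}$.
\item The elliptic region $E=\{x>t^{1/2}\}$, where the decay is faster.
\end{enumerate}
Let $\Pi$ be the projection to positive frequencies. For real $u$ we have $u=2\Re\Pi u$, so a bound for $\Pi u$ controls both $u$ and its Hilbert transform.

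\begin{proposition}\label{p:lin}
If $\|\xx u_0\|_{L^2}\le A$, then the solution of \eqref{lin} satisfies
\[
|\Pi u|\lesssim A\,t^{-1/2}\quad\text{everywhere},\qquad
|\Pi u|\lesssim A\Big(\frac1x+\frac1{\sqrt{tx}}\Big)\quad\text{in }E .
\]
\end{proposition}

\subsection{The nonlinear problem}
The flow \eqref{bo} conserves $\int u^2dx$ and has the scaling symmetry $u\mapsto\lambda u(\lambda^2t,\lambda x)$. It is globally well-posed in $H^1$ by Tao \cite{Tao}, in $L^2$ by Ionescu and Kenig \cite{IK}, and in $H^s$ for $s>-\frac12$ by Killip, Laurens and Vi\c{s}an \cite{KLV}. By the solution we always mean the $L^2$ solution. It depends continuously on $u_0\in L^2$, locally uniformly in time.

The equation is completely integrable. Its Lax operator acts on $L^2_+=\Pi L^2$ by
\[
L_u=D-T_u,\qquad T_uf=\Pi(uf).
\]
The scattering theory of $L_u$ was developed in \cite{FA,CW,KM,Wu1,Wu2}. In particular, Wu \cite{Wu1} proved that for localized potentials the eigenvalues are simple and finite in number. More recently, G\'erard \cite{G} found an explicit formula for the solution in terms of $L_{u_0}$.

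\subsection{Solitons and soliton resolution}
The solitons of \eqref{bo} are the translates of $Q_c(x-ct)$, where
\[
Q_c(x)=\frac{2c}{1+c^2x^2},\qquad \Pi Q_c(x)=\frac{i}{x+i/c},\qquad c>0.
\]
A soliton with speed $c$ corresponds to the eigenvalue $-c/2$ of $L_u$. Small potentials can create exponentially small eigenvalues \cite{PS}, which accounts for the time scale in \cite{IT}.

Asymptotic stability of solitons was proved by Kenig and Martel \cite{KeM}, and a form of local decay by Mu\~noz and Ponce \cite{MP}. Long time asymptotics for a class of rational data are studied in \cite{BGGM}. The closest earlier result for general data is the soliton resolution theorem of Gassot, G\'erard and Miller \cite{GGM}. Assuming that $u_0,xu_0\in H^1$ and that $x^2u_0$ is a constant plus an $L^2$ function, they show that the solution is a sum of solitons, a free wave, and an error which tends to zero in $H^1$. This gives a qualitative form of the conjecture for such data, without a rate. A pointwise rate slower than $t^{-1/4}$, for data smoother than ours, has been announced in \cite{PT}. To our knowledge the linear rate was not known globally in time, even for general small data.

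\subsection{The main results}
Let $\lambda_j$ be the negative eigenvalues of $L_{u_0}$, with eigenfunctions $\varphi_j$, and let $N$ be their number. We set
\begin{equation}\label{param}
c_j=2|\lambda_j|,\qquad x_j=\Re\frac{\langle xu_0,\varphi_j\rangle}{\langle u_0,\varphi_j\rangle},
\end{equation}
and define the remainder
\[
r(t,x)=u(t,x)-\sum_{j=1}^NQ_{c_j}(x-x_j-c_jt).
\]

\begin{theorem}\label{t:main}
Let $u_0$ be real, with
\begin{equation}\label{data}
\|\xx u_0\|_{L^2}\le A .
\end{equation}
Then $N\lesssim1$, and for all $t>0$ and $x\in\R$ we have
\begin{equation}\label{decay}
|\Pi r(t,x)|\lesssim (A+N)\,t^{-1/2}.
\end{equation}
In the elliptic region $E$, for $t\ge1$, we also have
\begin{equation}\label{decay-e}
|\Pi r(t,x)|\lesssim (A+N)\Big(\frac1x+\frac1{\sqrt{tx}}\Big).
\end{equation}
The implicit constants depend only on an upper bound for $A$.
\end{theorem}

No derivatives of the data are needed, and there is no spectral or genericity assumption. The constants stay bounded when an eigenvalue approaches the continuous spectrum. Negative times follow from the symmetry $u(t,x)\mapsto u(-t,-x)$.

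The second result gives soliton resolution under the same hypothesis. It also shows that the rate in \eqref{decay} is attained whenever the solitons do not carry all of the $L^2$ norm.

\begin{theorem}\label{t:scat}
Assume \eqref{data}. Then there is a real $u_+\in L^2$ such that
\[
\lim_{t\to\infty}\|r(t)-e^{t\partial_x|D|}u_+\|_{L^2}=0,\qquad
\|u_+\|_{L^2}^2=\|u_0\|_{L^2}^2-\sum_j\|Q_{c_j}\|_{L^2}^2 .
\]
Moreover,
\begin{equation}\label{lower}
\liminf_{t\to\infty}\ t\,\|r(t)\|_{L^\infty}^2\ge\frac1{2\pi}\|\hat u_+\|_{L^\infty}^2 .
\end{equation}
\end{theorem}

For small data we obtain the alternative conjectured in \cite{IT}.

\begin{theorem}\label{t:small}
Let $u_0\ne0$ satisfy \eqref{data} with $A=\epsilon\ll1$. Then exactly one of the following holds, with absolute constants.

\noindent a) $N=0$, and $|\Pi u|\lesssim\epsilon t^{-1/2}$ for all $t>0$. This is the case if $\int u_0\le-10\epsilon^2$.

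\noindent b) $N=1$, with $c_1\le2e^{-1/(3\epsilon)}$, and $|\Pi r|\lesssim t^{-1/2}$ for all $t>0$. This is the case if $\int u_0\ge0$. In addition,
\[
\liminf_{t\to\infty}\ t^{1/2}\|r(t)\|_{L^\infty}\ge\tfrac12 .
\]
\end{theorem}

Thus the factor $\epsilon$ in the bound of \cite{IT} survives for all time in case (a), but cannot be kept in case (b), however small the data.

The proof follows the scheme which Ifrim, Koch and Tataru \cite{IKT} used for KdV up to the time when solitons emerge; see also \cite{IT,IS,By}. One bounds the solution using conserved quantities, propagates a nonlinear replacement for the vector field of the linear flow, and deduces decay from a nonlinear Klainerman--Sobolev inequality at fixed time. In \cite{IKT} that inequality is proved under a smallness bootstrap assumption, which fails when a soliton forms.

The new ingredient here is a Klainerman--Sobolev inequality with no smallness assumption. We apply the resolvent of $L_{u(t)}$ to the nonlinear vector field. At each point $(t,x)$ this gives a differential equation in the spectral parameter, in which $\Pi u(t,x)$ is a coefficient. Positivity of a spectral measure then takes the place of the bootstrap, and the solitons appear as residues.

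Several of the algebraic tools are known. The vector field is the holomorphic form of the one in \cite{IT}, and its commutation properties underlie the explicit formula \cite{G,KLV}; see also \cite{Sun}. Differentiating Jost functions in the spectral parameter goes back to \cite{FA}. The identity \eqref{wu} is in \cite{Wu1}, and \eqref{trace} is a trace formula from \cite{KM}. We reprove these under our hypotheses. For Theorem~\ref{t:scat} we follow the strategy of \cite{GGM}, which is to compute a weak limit from the explicit formula and then compare norms.

Section~\ref{s:lin} contains the linear analysis. In Section~\ref{s:nonlin} we reduce Theorem~\ref{t:main} to three steps, which are carried out in Sections~\ref{s:spec}--\ref{s:KS}. Theorems~\ref{t:scat} and~\ref{t:small} are proved in Section~\ref{s:scat}.

\subsection{Notations}
We write $\xx=(1+x^2)^{1/2}$, $\hat f(\xi)=\int e^{-ix\xi}f\,dx$ and $\langle f,h\rangle=\int f\bar h\,dx$. The $L^2$ norm is $\|\cdot\|$, and $H^1_+=H^1\cap L^2_+$. We set
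\[
q=\Pi u,\qquad q_0=\Pi u_0,\qquad L_0=L_{u_0},\qquad M=\int u_0\,dx,
\]
so that $|M|\le\sqrt\pi A$. We may assume that $u_0\neq0$. Unless stated otherwise, implicit constants depend only on an upper bound for $A$.

\section{Linear analysis}\label{s:lin}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
We have
\[
\Pi u(t,x)=\frac1{2\pi}\int_0^\infty e^{i(x\xi+t\xi^2)}\hat u_0(\xi)\,d\xi .
\]
This is the convolution of $u_0\in L^1$ with a Fresnel integral of size $O(t^{-1/2})$, which gives the first bound. For $x>0$, an integration by parts yields
\[
|\Pi u|\lesssim\frac{|\hat u_0(0)|}{x}+\int_0^\infty\Big(\frac{|\hat u_0'|}{x+2t\xi}+\frac{t|\hat u_0|}{(x+2t\xi)^2}\Big)d\xi
\lesssim\frac Ax+\frac A{\sqrt{tx}} .\qedhere
\]
\end{proof}

The factor $(x+2t\xi)^{-1}$ is a multiple of the resolvent of $D$ at the point $-x/2t$. In the nonlinear problem we use the resolvent of $L=L_u$ instead, and we now collect its properties for a fixed real $u\in L^2$.

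The operator $T_u$ is compact from $H^1_+$ to $L^2_+$. So $L$ is self-adjoint on $H^1_+$, with essential spectrum $[0,\infty)$. The inequality $\|f\|_{L^4}^4\lesssim\|f\|^2\langle Df,f\rangle$ gives
\begin{equation}\label{bottom}
L\ge-C_0\|u\|^2
\end{equation}
with an absolute constant $C_0$. For $k\notin\sigma(L)$, the resolvent $R_k=(L-k)^{-1}:L^2_+\to H^1_+$ depends continuously on $u\in L^2$.

On $L^2_+$, multiplication by $x$ is replaced by the operator
\[
\widehat{Gf}=i\partial_\xi\hat f\quad(\xi>0),\qquad \Dom G=\{f\in L^2_+:\hat f\in H^1(0,\infty)\}.
\]
Let $I(f)=\hat f(0+)$. For $f,h\in\Dom G$ and $\xx v\in L^2$ we have
\begin{gather}
Gf=xf-\frac{i}{2\pi}I(f),\qquad G\Pi v=\Pi(xv),\label{G1}\\
\langle Gf,h\rangle-\langle f,Gh\rangle=-\frac i{2\pi}I(f)\overline{I(h)} .\label{G2}
\end{gather}

\begin{lemma}\label{l:comm}
Let $\xx u\in L^2$ and $k\notin[0,\infty)$. Suppose that $h\in H^1_+$ and that $f=(L-k)h$ belongs to $\Dom G$. Then $h\in\Dom G$, $Gh\in H^1_+$, and
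\begin{align}
(L-k)Gh&=Gf-ih+\frac i{2\pi}I(h)q,\label{comm}\\
-kI(h)&=I(f)+\langle h,q\rangle .\label{Ih}
\end{align}
\end{lemma}

\begin{proof}
For $\xi>0$ we have $(\xi-k)\hat h=\hat f+\widehat{uh}$. Since $h$ is bounded, the right side is in $H^1(0,\infty)$, and so $h\in\Dom G$. Letting $\xi\to0$ gives \eqref{Ih}. Differentiating in $\xi$ gives $Gh\in H^1_+$ and
\[
(D-k)Gh=Gf-ih+\Pi(xuh).
\]
Substituting $xh=Gh+\frac i{2\pi}I(h)$ we obtain \eqref{comm}.
\end{proof}

In particular, if $\xx u\in L^2$, $f\in\Dom G$ and $k\notin\sigma(L)$, then
\begin{equation}\label{GR}
GR_kf=R_kGf-iR_k^2f+\frac i{2\pi}I(R_kf)R_kq .
\end{equation}

Now fix $x\in\R$. We define the Jost function $m$ and the vectors $e_k\in L^2_+$ by
\[
m(k)=1+(R_kq)(x),\qquad (R_kf)(x)=\langle f,e_k\rangle\quad\text{for } f\in L^2_+ .
\]
The resolvent identity gives
\begin{equation}\label{m-diff}
m(k)-m(k')=(k-k')\langle R_{k'}q,e_k\rangle,\qquad m'(k)=\langle R_kq,e_k\rangle ,
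\end{equation}
as well as $e_k=(L+i)R_{\bar k}e_i$. Let $\nu$ be $1+\lambda^2$ times the spectral measure of $e_i$. This is a positive measure on $\sigma(L)$, the local density of states at $x$, and
\[
\|e_k\|^2=\int\frac{d\nu(\lambda)}{|\lambda-k|^2},\qquad
\langle e_{\bar k},e_k\rangle=\int\frac{d\nu(\lambda)}{(\lambda-k)^2}.
\]

\begin{lemma}\label{l:green}
For every real $u\in L^2$ and every $k\notin\sigma(L)$,
\begin{equation}\label{green}
\int\frac{d\nu(\lambda)}{(\lambda-k)^2}=-\frac{m(k)\overline{m(\bar k)}}{2\pi k}.
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous in $u\in L^2$, so we may assume that $\xx u\in L^2$. For $z=x+i\tau$ with $\tau>0$, define $\delta_z\in L^2_+$ by $\hat\delta_z(\xi)=e^{-i\xi\bar z}$ for $\xi>0$. Then $\langle f,\delta_z\rangle=f(z)$ is the value of the holomorphic extension of $f$, and
\[
G\delta_z=\bar z\delta_z,\qquad I(\delta_z)=1,\qquad\|\delta_z\|^2=(4\pi\tau)^{-1}.
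\]
Since $|f(z)-f(x)|\lesssim\tau^{1/2}\|f\|_{H^1}$, we have $R_{\bar k}\delta_z\to e_k$ in $L^2$ as $\tau\to0$.

Let $h=R_k\delta_z$. We apply \eqref{GR} to $\delta_z$, pair the result with $\delta_z$, and use \eqref{G2}. This gives
\[
2\tau h(z)+\langle R_k\delta_z,R_{\bar k}\delta_z\rangle=\frac1{2\pi}I(h)\big(1+(R_kq)(z)\big).
\]
By \eqref{Ih}, $-kI(h)=1+\overline{(R_{\bar k}q)(z)}$. Also $h(z)=O(\tau^{-1/2})$. Letting $\tau\to0$ we obtain \eqref{green}.
\end{proof}

\section{The global nonlinear result}\label{s:nonlin}

We state the three steps of the proof of Theorem~\ref{t:main}, and then combine them. We assume \eqref{data} throughout, and write
\[
b=A+N .
\]

\medskip
\textbf{I. Spectral estimates for the data.}
Let $\mu$ be the spectral measure of $q_0$ for $L_0$, and let
\[
\Delta(k)=M+\int\frac{d\mu(\lambda)}{\lambda-k},\qquad k\notin\sigma(L_0).
\]
These are conserved quantities. They play the role of the low frequency Besov bound in \cite{IKT}.

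\begin{proposition}\label{p:disc}
a) The negative eigenvalues of $L_0$ are simple, and
\[
N\lesssim1,\qquad|\lambda_j|\lesssim1,\qquad\mu(\{\lambda_j\})=2\pi|\lambda_j| .
\]
There is $\delta\in(0,\frac18]$, depending only on an upper bound for $A$, such that the discs $B_j(4)$ are disjoint, where
\[
B_j(s)=\{k\in\mathbb C:|k-\lambda_j|\le s\delta|\lambda_j|\}.
\]

\noindent b) We have $\mu(\{0\})=0$, and
\begin{gather}
\int_0^\infty\frac{d\mu}{\lambda}=2\pi N-M,\label{trace}\\
\frac{\Delta(k)}{2\pi k}=\sum_j\frac1{k-\lambda_j}+\frac1{2\pi}\int_0^\infty\frac{d\mu}{\lambda(\lambda-k)} .\label{Delta-rep}
\end{gather}

\noindent c) Let $d_j$ be the value at $\lambda_j$ of $\frac{\Delta(k)}{2\pi k}-\frac1{k-\lambda_j}$, and let $\gamma_j=\langle xu_0,\varphi_j\rangle/\langle u_0,\varphi_j\rangle$. Then
\begin{equation}\label{pj}
id_j-\gamma_j=-x_j+\frac i{c_j},\qquad |x_j|\lesssim\frac1{c_j}.
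\end{equation}
\end{proposition}

We call $k\ne0$ \emph{regular} if $\dist(k,\sigma(L_0))\ge\delta|k|$. For regular $k$,
\begin{equation}\label{reg}
|\lambda-k|\approx|\lambda|+|k|,\qquad\lambda\in\sigma(L_0).
\end{equation}
If $|k-\lambda_j|<\delta|k|$ then $k\in B_j(2)$. So every point of the left half-plane outside the discs $B_j(2)$ is regular. This includes the circles $\partial B_j(3)$. It follows that every interval $[-2\kappa,-\kappa]$ contains a regular point, namely $-\kappa$ or one of the points $(1+3\delta)\lambda_j$.

\begin{proposition}\label{p:Delta}
If $k$ is regular, then
\begin{equation}\label{D-reg}
|\Delta(k)|\lesssim b,\qquad\int\frac{d\mu}{|\lambda-k|^2}\lesssim\frac{b^2}{|k|}.
\end{equation}
If $\Re k>0$ and $\Im k\neq0$, then
\begin{equation}\label{D-pos}
|\Delta(k)|\lesssim b,\qquad\int\frac{d\mu}{|\lambda-k|^2}\lesssim\frac{b^2}{|\Im k|}.
\end{equation}
In particular, $\mu$ has a bounded density on $[0,\infty)$.
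\end{proposition}

Both propositions are proved in Section~\ref{s:spec}.

\medskip
\textbf{II. Uniform bounds for the nonlinear vector field.}
For positive frequencies, the linear flow commutes with $G+2tD$. The nonlinear counterpart is
\[
J^{\NL}u=(G+2tL_u)\Pi u .
\]
For rough data the two terms need not be in $L^2$ separately, so we record the result in resolvent form.

\begin{proposition}\label{p:J}
Let $t>0$, $L=L_{u(t)}$ and $q=\Pi u(t)$. There is $g\in L^2_+$, with $\|g\|\le A$, such that the following hold.

\noindent a) $\sigma(L)=\sigma(L_0)$, the spectral measure of $q$ for $L$ is $\mu$, and the spectral projection $\Pi_j$ of $L$ at $\lambda_j$ satisfies $\Pi_jg=\gamma_j\Pi_jq$.

\noindent b) The function $q$ is continuous, and for all $x\in\R$ and $k\notin\sigma(L)$,
\begin{equation}\label{star}
2tq(x)+(x+2tk)\big(m(k)-1\big)+im'(k)+\frac{i\Delta(k)}{2\pi k}m(k)=\langle g,e_k\rangle .
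\end{equation}
\end{proposition}

This is proved in Section~\ref{s:J}. For smooth solutions, $g=J^{\NL}u$.

\medskip
\textbf{III. Nonlinear Klainerman--Sobolev inequalities.}
The last step takes place at a fixed time. It uses only Step I, the conclusions of Proposition~\ref{p:J}, and the bound $\|u(t)\|\le A$. We set
\[
k_*=-\frac x{2t},\qquad s_j=\Pi Q_{c_j}(x-x_j-c_jt)=\frac{i}{x-x_j-c_jt+i/c_j}.
\]

\begin{proposition}\label{p:KS}
a) If $t\le1$ or $x\le t^{1/2}$, then $|q(t,x)|\lesssim b\,t^{-1/2}$.

\noindent b) Let $t\ge1$ and $x>t^{1/2}$. If $k_*$ is in none of the discs $B_j(2)$, then
\[
|q(t,x)|\lesssim b\Big(\frac1x+\frac1{\sqrt{tx}}\Big).
\]
If $k_*\in B_j(2)$, then $|q(t,x)-s_j|\lesssim1/x$.
\end{proposition}

This is proved in Section~\ref{s:KS}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $\Pi r=q-\sum s_j$, it remains to bound the solitons which are not subtracted in Proposition~\ref{p:KS}. By \eqref{pj},
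\[
|s_j|^{-1}\gtrsim|x-c_jt|+c_j^{-1}=2t|k_*-\lambda_j|+c_j^{-1}.
\]
If $k_*\notin B_j(2)$, the right side is $\gtrsim|x|+tc_j+c_j^{-1}\ge|x|+t^{1/2}$, which is enough for both \eqref{decay} and \eqref{decay-e}. If $k_*\in B_j(2)$ and $x\le t^{1/2}$, then $|s_j|\le c_j\lesssim t^{-1/2}$. Finally, if $t\le1$ then $|s_j|\le c_j\lesssim t^{-1/2}$. Summing over $j$ and using $N\le b$ completes the proof.
\end{proof}

\section{Spectral estimates}\label{s:spec}

In this section $R_k$ is the resolvent of $L_0$, and $g_0=Gq_0=\Pi(xu_0)$. Thus $\|q_0\|\le A$ and $\|g_0\|\le A$.

Both propositions follow from a Riccati equation for $\Delta$. By \eqref{Ih} we have $I(R_kq_0)=-\Delta(k)/k$. We apply \eqref{GR} to $q_0$, pair with $q_0$, and use \eqref{G2}. The terms containing $M$ cancel, and we are left with
\begin{equation}\label{ric}
\Delta'+\frac{\Delta^2}{2\pi k}=\mathcal E,\qquad
\mathcal E=i\langle R_kq_0,g_0\rangle-i\langle R_kg_0,q_0\rangle .
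\end{equation}
Since $\|R_{\bar k}q_0\|=\|R_kq_0\|$, we have
\begin{equation}\label{E}
|\mathcal E|\le2A\|R_kq_0\| .
\end{equation}
Here $\|R_kq_0\|^2$ equals $\Delta'(k)$ for real $k$, and $\Im\Delta(k)/\Im k$ otherwise.

\subsection{Proof of Proposition~\ref{p:disc}}
a) Let $L_0\varphi=\lambda\varphi$ with $\lambda<0$. We apply Lemma~\ref{l:comm} with $h=\varphi$, $k=\lambda$ and $f=0$. Pairing \eqref{comm} with $\varphi$ and using \eqref{Ih}, we get
\begin{equation}\label{wu}
|\langle q_0,\varphi\rangle|^2=2\pi|\lambda|\,\|\varphi\|^2 .
\end{equation}
No eigenfunction is orthogonal to $q_0$, so $\lambda$ is simple and $\mu(\{\lambda\})=2\pi|\lambda|$. The negative eigenvalues are therefore exactly the poles of $\Delta$. On the negative axis $\Delta$ is real and increasing between poles. It tends to $+\infty$ to the left of each pole, and to $-\infty$ to the right.

For $k=-\kappa<0$, \eqref{E} gives $|\mathcal E|\le\frac12\Delta'+2A^2$. Hence
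\begin{equation}\label{neg}
\frac{\Delta^2}{3\pi\kappa}-2A^2\le\Delta'\le\frac{\Delta^2}{\pi\kappa}+4A^2 .
\end{equation}
By \eqref{bottom}, all the eigenvalues lie in $[-C_0A^2,0)$, where $4A^2\lesssim1/\kappa$. So for consecutive eigenvalues $\lambda<\tilde\lambda$,
\[
\pi=\int_\lambda^{\tilde\lambda}\frac{\Delta'}{1+\Delta^2}\,dk\lesssim\log\frac{\lambda}{\tilde\lambda}.
\]
This gives the separation of the discs.

Next we use a barrier. We claim that
\begin{equation}\label{barrier}
\Delta(k_0)<8A^2k_0,\quad -\frac1{8A^2}<k_0<0
\quad\Longrightarrow\quad\Delta(k)<8A^2k\ \text{ on }[k_0,0).
\end{equation}
Indeed, equality would have to occur before any pole. At the first point of equality we would have $\Delta'\ge8A^2$, whereas \eqref{neg} gives $\Delta'\le(8/\pi+4)A^2<8A^2$.

In particular there is no pole in $[k_0,0)$. Since $\Delta\to-\infty$ to the right of a pole, there is at most one eigenvalue in $(-\frac1{8A^2},0)$. Together with the separation, this gives $N\lesssim1$.

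\smallskip
b) By monotonicity, $\Delta(0-)$ exists in $(-\infty,+\infty]$. Suppose it is not zero. Then $1/\Delta$ is bounded near $0-$, while \eqref{neg} gives $(-1/\Delta)'\ge(3\pi\kappa)^{-1}-O(1)$, which is not integrable. This is a contradiction, so $\Delta(0-)=0$. Monotone convergence now gives $\mu(\{0\})=0$ and \eqref{trace}. Then \eqref{Delta-rep} follows by writing $\Delta(k)=\Delta(k)-\Delta(0-)$.

\smallskip
c) We compare the coefficients of $(\lambda_j-k)^{-1}$ in \eqref{ric}. By \eqref{Delta-rep}, $d_j$ is real and the coefficient on the left is $-2\pi-4\pi\lambda_jd_j$. The component of $g_0$ along $\varphi_j$ is $\gamma_j$ times that of $q_0$. So by \eqref{wu}, the coefficient on the right is $-4\pi\lambda_j\Im\gamma_j$. Hence $d_j-\Im\gamma_j=1/c_j$, which is the identity in \eqref{pj}. Finally, by \eqref{wu},
\[
|x_j|\le|\gamma_j|\le A(2\pi|\lambda_j|)^{-1/2}\lesssim1/c_j .\qquad\qed
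\]

\subsection{Proof of Proposition~\ref{p:Delta}}
If $k$ is regular, then \eqref{trace} and \eqref{Delta-rep} give
\[
|\Delta(k)|\le\delta^{-1}(4\pi N-M)\lesssim b .
\]
For regular $k=-\kappa<0$, we bound $\|R_kq_0\|^2=\Delta'(k)$ by \eqref{neg} if $\kappa\le1$, and by $A^2(\delta\kappa)^{-2}$ if $\kappa\ge1$. In both cases we get $O(b^2/\kappa)$. By \eqref{reg}, this bound extends to all regular $k$. This proves \eqref{D-reg}.

For \eqref{D-pos}, by symmetry it suffices to take $k=\lambda+iy$ with $\lambda,y>0$. We must show that
\[
|\Delta|\lesssim b,\qquad \Im\Delta\lesssim b^2 .
\]
If $y\ge\lambda$ then $k$ is regular. If $y\ge1$ then $|\Delta-M|\le A^2$. So both bounds hold for $y\ge y_0=\min(\lambda,1)$, and we integrate \eqref{ric} downward from $y_0$.

The quadratic term has a favorable sign. Indeed, \eqref{Delta-rep} shows that
\[
\Im\frac{\Delta}{2\pi k}\ge-\frac{Ny}{\lambda^2}.
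\]
Since $\Im\Delta>0$, the function $\Delta$ does not vanish. By \eqref{ric} and \eqref{E},
\[
\partial_y|\Delta|\ge|\Delta|\,\Im\frac{\Delta}{2\pi k}-|\mathcal E|
\ge-\frac{Ny}{\lambda^2}|\Delta|-2A\Big(\frac{|\Delta|}{y}\Big)^{1/2}.
\]
This is a linear inequality for $|\Delta|^{1/2}$. Gronwall's inequality on $(0,y_0]$ gives $|\Delta|^{1/2}\lesssim b^{1/2}+A$, and so $|\Delta|\lesssim b$.

Returning to \eqref{ric}, we now have
\[
|\partial_y\Im\Delta|\lesssim\frac{b^2}{\lambda}+A\Big(\frac{\Im\Delta}{y}\Big)^{1/2}.
\]
So the maximum $X$ of $\Im\Delta$ over $[y,y_0]$ satisfies $X\lesssim b^2+AX^{1/2}$, and thus $X\lesssim b^2$. The density bound follows by Stieltjes inversion, since $\mu(\{0\})=0$. \qed

\section{Bounds for \texorpdfstring{$J^{\NL}u$}{the nonlinear vector field}}\label{s:J}

Here we prove Proposition~\ref{p:J}.

\subsection{Smooth solutions}
Suppose first that $u_0\in C_c^\infty$. Then $u$ is continuous in time with values in $H^s$ for every $s$, and $\xx^2u$ is continuous with values in $L^2$; see \cite{Io,FP}. By interpolation, $\xx u$ is continuous with values in every $H^s$. Hence $q$ and all its $x$ derivatives are $C^1$ in time with values in $\Dom G$. This justifies the computations below. Also $I(q)=M$ for all $t$.

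We use the Lax pair in the form given in \cite{G}:
\[
\partial_tL=[B,L],\qquad B=i\big(T_{|D|u}-T_u^2\big).
\]
The operator $B$ is bounded and skew-adjoint. Let $V_t=BV$ with $V(0)=1$, and let $U(t)=V(t)e^{itL_0^2}$. Then $U$ is unitary, $L(t)=UL_0U^*$, and $U$ is the propagator of the skew-symmetric operator
\[
P=B+iL^2=iD^2-2T_u\partial_x-2T_{\bar q_x}.
\]
Projecting \eqref{bo} to positive frequencies gives $q_t=Pq$.

By \eqref{G1}, $[G,T_v]f=\frac i{2\pi}I(f)\Pi v$. We also have
\[
[G,\partial_x]=-1,\qquad I(f_x)=0,\qquad\Pi\bar q_x=0 .
\]
It follows that
\[
[G,P]=-2D+2T_u=-2L .
\]
Since $\partial_tL=[P,L]$, the function $g=Gq+2tLq$ solves $g_t=Pg$. Thus $q(t)=U(t)q_0$ and $g(t)=U(t)g_0$. In particular, the quantities
\begin{equation}\label{cons}
\|g\|,\qquad\langle R_kq,q\rangle,\qquad\langle R_kg,q\rangle
\end{equation}
are conserved.

Now we apply \eqref{GR} to $q$ at time $t$, and evaluate at $x$. By \eqref{Ih} and \eqref{cons}, $I(R_kq)=-\Delta/k$. Further,
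\begin{align*}
(GR_kq)(x)&=x(m-1)+\frac{i\Delta}{2\pi k},\\
(R_kGq)(x)&=(R_kg)(x)-2tq(x)-2tk(m-1),
\end{align*}
and $(R_k^2q)(x)=m'$. Substituting these in \eqref{GR} gives \eqref{star}.

\subsection{General data}
Choose $u_0^n\in C_c^\infty$ with $\xx(u_0^n-u_0)\to0$ in $L^2$, and fix $t>0$. Then $u^n(t)\to u(t)$ in $L^2$. Along a subsequence, $g^n(t)$ converges weakly to some $g$ with $\|g\|\le A$.

The resolvents converge in norm, both at time $0$ and at time $t$. Since $L_{u^n(t)}$ is unitarily equivalent to $L_{u_0^n}$, the operators $L$ and $L_0$ have the same spectrum, and their isolated eigenvalues have the same multiplicities.

For nonreal $k$, the conservation of the last two quantities in \eqref{cons} passes to the limit. The first of them determines the spectral measure of $q$. The residue of the second at $\lambda_j$ gives $\langle\Pi_jg,q\rangle=\gamma_j\|\Pi_jq\|^2$. Since $\Pi_j$ has rank one and $\Pi_jq\neq0$, we get $\Pi_jg=\gamma_j\Pi_jq$. This proves (a).

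For nonreal $k$, the identity \eqref{star} passes to the limit in the sense of distributions in $x$. All of its terms other than the first are continuous in $x$, so $q$ is continuous as well. By continuity in $k$, \eqref{star} holds for all $k\notin\sigma(L)$. \qed

\section{Klainerman--Sobolev estimates}\label{s:KS}

Here we prove Proposition~\ref{p:KS}. We fix $t$ and $x$, and note that
\[
x+2tk=2t(k-k_*).
\]
So \eqref{star} determines $q(x)$ when $k$ is close to $k_*$, provided that we can bound $m$ and $e_k$ there. Since $q$ has spectral measure $\mu$, Proposition~\ref{p:Delta} provides bounds for $\|R_kq\|$.

\medskip
\textbf{A. Short times.}
Let $t\le1$, and take $k=k_*+iy$ with $y=(1+2A^2)/t$. We have
\[
\|(D-k)^{-1}\|_{L^2\to L^\infty}\le(2y)^{-1/2},
\]
and therefore $\|T_u(D-k)^{-1}\|_{L^2\to L^2}\le\frac12$. A Neumann series gives $\|e_k\|\lesssim t^{1/2}$. Hence
\[
|m-1|+|\langle g,e_k\rangle|\lesssim At^{1/2},\qquad|m'|\lesssim At^{3/2},\qquad|\Delta|\lesssim A .
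\]
Also $|x+2tk|\lesssim1$ and $|k|\ge1/t$. So \eqref{star} gives $t|q(x)|\lesssim At^{1/2}$, as needed.

From now on $t\ge1$.

\medskip
\textbf{B. An a priori bound.}
This step replaces the bootstrap assumption. For $\kappa>0$ let
\[
\Theta(\kappa)^2=\kappa\int\frac{d\nu}{\lambda^2+\kappa^2}.
\]
Since $\nu$ is positive, $\kappa\Theta^2$ is nondecreasing and $\Theta^2/\kappa$ is nonincreasing. Thus
\begin{equation}\label{slow}
\Theta(\kappa)\le\max\Big(\frac\kappa{\kappa'},\frac{\kappa'}\kappa\Big)^{1/2}\Theta(\kappa').
\end{equation}
For regular $k$, \eqref{reg} shows that
\begin{equation}\label{e-reg}
\|e_k\|\approx|k|^{-1/2}\Theta(|k|).
\end{equation}
For negative $k$, Lemma~\ref{l:green} says that $|m(k)|^2=2\pi|k|\,\|e_k\|^2$. Hence
\begin{equation}\label{m-neg}
|m(-\kappa)|\approx\Theta(\kappa)\qquad\text{if $-\kappa$ is regular}.
\end{equation}
Any regular $k$ can be compared with a regular negative point of comparable size, using \eqref{m-diff}, \eqref{D-reg} and \eqref{e-reg}. This gives
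\begin{equation}\label{m-reg}
|m(k)|\lesssim\Theta(|k|),\qquad|m'(k)|\lesssim b|k|^{-1}\Theta(|k|).
\end{equation}
Inserting these bounds in \eqref{star}, we obtain for all regular $k$
\begin{equation}\label{star-reg}
\big|2tq(x)+(x+2tk)(m(k)-1)\big|\lesssim b\big(|k|^{-1}+|k|^{-1/2}\big)\Theta(|k|).
\end{equation}

\begin{lemma}\label{l:apriori}
Let $\kappa_0=t^{-1/2}+|x|/t$. Then $\Theta(\kappa_0)\lesssim1$.
\end{lemma}

\begin{proof}
Let $K\ge1$, and let $k=-\kappa$ be regular with $\kappa\ge K\kappa_0$. Then $t\kappa\le|x+2tk|\le3t\kappa$. Since $t\ge1$, \eqref{star-reg} gives
\[
\Big|m(k)-1+\frac{2tq(x)}{x+2tk}\Big|\lesssim K^{-3/2}\Theta(\kappa).
\]
We fix $K\approx1$ so large that, by \eqref{m-neg}, the left side is at most $\frac12|m(k)|$. Then
\begin{equation}\label{two}
\Theta(\kappa)\lesssim1+\frac{|q(x)|}\kappa,\qquad\frac{|q(x)|}\kappa\lesssim1+\Theta(\kappa).
\end{equation}
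Every interval $[-2\kappa,-\kappa]$ contains a regular point. So by \eqref{slow}, these bounds hold for all $\kappa\ge K\kappa_0$.

Now take $\kappa=K\kappa_0$ and $\kappa'=\max(\kappa,|q(x)|)$. The first bound in \eqref{two} gives $\Theta(\kappa')\lesssim1$. By \eqref{slow}, $\Theta(\kappa)\lesssim(\kappa'/\kappa)^{1/2}$. The second bound in \eqref{two} then yields
\[
\frac{\kappa'}\kappa\lesssim\Big(\frac{\kappa'}\kappa\Big)^{1/2}.
\]
Hence $\kappa'\approx\kappa_0$, and the lemma follows from \eqref{slow}.
\end{proof}

\medskip
\textbf{C. Pointwise estimate in the self-similar and hyperbolic regions.}
Let $x\le t^{1/2}$. For $k=k_*+iy$ with $t^{-1/2}\le y\le\kappa_0$ we set
\[
n(y)=y\|e_k\|^2=y\|e_{\bar k}\|^2,\qquad \ell(y)=1+\log(\kappa_0/y).
\]
We claim that
\begin{equation}\label{claim}
\begin{gathered}
|\Delta(k)|\lesssim b,\qquad y\|R_kq\|^2\lesssim b^2,\\
n(y)\lesssim1,\qquad|m(k)|+|m(\bar k)|\lesssim\ell(y).
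\end{gathered}
\end{equation}

In the self-similar region, $k$ and $\bar k$ are regular and $|k|\approx y\approx\kappa_0$. So \eqref{claim} follows from \eqref{D-reg}, \eqref{e-reg}, \eqref{m-reg} and Lemma~\ref{l:apriori}.

In the hyperbolic region we have $k_*\approx\kappa_0$, and the first two bounds are \eqref{D-pos}. The last two hold at $y=\kappa_0$, where $k$ and $\bar k$ are regular. For smaller $y$ we use Lemma~\ref{l:green} and \eqref{m-diff}, which give
\[
|n'(y)|=\Big|\Re\int\frac{d\nu}{(\lambda-k)^2}\Big|\lesssim\frac{|m(k)||m(\bar k)|}{\kappa_0},
\qquad|\partial_ym(k_*\pm iy)|\lesssim\frac{n(y)^{1/2}}{y}.
\]
Let $n^*(y)=1+\max_{[y,\kappa_0]}n$. Integrating the second inequality, we get $|m(k_*\pm iy)|\lesssim\ell(y)n^*(y)^{1/2}$. Integrating the first, we then get
\[
n^*(y)\lesssim1+\frac1{\kappa_0}\int_y^{\kappa_0}\ell(s)^2n^*(s)\,ds .
\]
Since $\int_0^{\kappa_0}\ell^2\,ds=5\kappa_0$, Gronwall's inequality gives $n^*\lesssim1$. This proves \eqref{claim}.

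Now take $y=t^{-1/2}$. To avoid the logarithm in the bound for $m$, we add the identities \eqref{star} at $k$ and at $\bar k$. Their second terms combine into $2ity(m(k)-m(\bar k))$. By \eqref{m-diff} and \eqref{claim},
\[
|m(k)-m(\bar k)|\le2y\|R_kq\|\|e_k\|\lesssim b .
\]
At both points, the remaining terms satisfy
\[
|m'|\lesssim\frac by,\qquad
\Big|\frac{\Delta m}{k}\Big|\lesssim\frac{b\,\ell(y)}{\kappa_0}\le\frac by,\qquad
|\langle g,e_k\rangle|\lesssim\frac{A}{y^{1/2}} .
\]
Therefore
\[
t|q(x)|\lesssim b\big(ty+y^{-1}+y^{-1/2}\big)\lesssim b\,t^{1/2}.
\]
This completes the proof of part (a).

\medskip
\textbf{D. Pointwise estimate in the elliptic region.}
Let $x>t^{1/2}$, so that $-k_*\approx\kappa_0\approx x/t$. If $k_*$ is in none of the discs $B_j(2)$, then it is regular. In that case \eqref{star-reg} at $k=k_*$ and Lemma~\ref{l:apriori} give the desired bound.

Suppose instead that $k_*\in B_j(2)$. Then $\kappa_0\approx|\lambda_j|\lesssim1$. Let $q_j=(\Pi_jq)(x)$ and write
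\[
m(k)=\frac{q_j}{\lambda_j-k}+\tilde m(k),
\]
where $\tilde m$ is holomorphic in a neighborhood of $B_j(3)$. Then
\begin{equation}\label{split}
2tq(x)+(x+2tk)(m(k)-1)=\frac{(x+2t\lambda_j)q_j}{\lambda_j-k}+F(k),
\end{equation}
with the holomorphic function
\[
F(k)=2t\big(q(x)-q_j\big)+2t(k-k_*)\big(\tilde m(k)-1\big).
\]

The circle $\partial B_j(3)$ consists of regular points. By \eqref{star-reg} and Lemma~\ref{l:apriori}, the left side of \eqref{split} is $O(1/\kappa_0)$ on it. By Cauchy's formula the residue is $O(1)$. So $|F|\lesssim1/\kappa_0$ on the circle, and hence in the disc. Taking $k=k_*$ we obtain
\begin{equation}\label{qj}
|q(x)-q_j|\lesssim\frac1{t\kappa_0}\approx\frac1x .
\end{equation}
Next we apply the maximum principle to
\[
\tilde m(k)-1=\frac{F(k)-F(k_*)}{2t(k-k_*)} .
\]
Since $|k-k_*|\gtrsim\kappa_0$ on the circle, we get
\begin{equation}\label{mtilde}
|\tilde m(\lambda_j)-1|\lesssim\frac1{t\kappa_0^2}.
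\end{equation}

To identify $q_j$, we compare the coefficients of $(\lambda_j-k)^{-1}$ in \eqref{star}. The term $m'$ does not contribute. Using \eqref{Delta-rep} and $\Pi_jg=\gamma_j\Pi_jq$, we find
\[
(x+2t\lambda_j)q_j+id_jq_j-i\tilde m(\lambda_j)=\gamma_jq_j .
\]
By \eqref{pj}, this says that $q_j=\tilde m(\lambda_j)s_j$. Since $|s_j|\le c_j\lesssim\kappa_0$, \eqref{mtilde} gives $|q_j-s_j|\lesssim1/x$. Together with \eqref{qj}, this proves part (b). \qed

\section{Scattering and optimality}\label{s:scat}

\subsection{The weak limit}
We first compare the solution with the group generated by $L_0$.

\begin{lemma}\label{l:weak}
Let $\hat h\in C_c^\infty(\xi_1,\xi_2)$ with $0<\xi_1<\xi_2<\infty$. Then for $1\le T\le2t\xi_1$,
\[
\big|\langle q(t),e^{itD^2}h\rangle-\langle e^{iTL_0}q_0,e^{iTD}h\rangle\big|\lesssim T^{-1/2}+T^3t^{-1}.
\]
The implicit constant depends only on $h$, $\xi_1$, $\xi_2$ and an upper bound for $A$.
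\end{lemma}

\begin{proof}
The left side is continuous in $u_0\in L^2$, so we may assume that $u_0\in C_c^\infty$. Let
\[
Y_0=G-2tD=e^{-itD^2}Ge^{itD^2},\qquad Y=G-2tL_0=Y_0+2tT_{u_0}.
\]
These operators have the same domain, on which $I$ is continuous, and both satisfy \eqref{G2}. The operators $-iY_0$ and $-iY$ generate contraction semigroups. G\'erard's formula \cite{G} states that
\[
q(t,z)=\frac1{2\pi i}I\big((Y-z)^{-1}q_0\big),\qquad\Im z>0 .
\]
Set $f_\xi=e^{-i\xi Y}q_0$ for $\xi\ge0$. Since $(Y-z)^{-1}=i\int_0^\infty e^{i\xi z}e^{-i\xi Y}d\xi$, the formula means that $I(f_\xi)=\hat q(t,\xi)$. By \eqref{G2},
\[
\partial_\eta\langle f_{\xi+\eta},f_\eta\rangle=-\frac1{2\pi}\hat q(t,\xi+\eta)\overline{\hat q(t,\eta)} .
\]
Taking $\xi=0$ and using $\|q(t)\|=\|q_0\|$, we see that $\|f_\eta\|\to0$ as $\eta\to\infty$. Integrating in $\eta$ for general $\xi$ then gives
\begin{equation}\label{corr}
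\langle f_\xi,q_0\rangle=\widehat{|q(t)|^2}(\xi).
\end{equation}

The free evolution $h_\xi=e^{-i\xi Y_0}h$ is given by
\begin{equation}\label{hxi}
\hat h_\xi(\eta)=e^{it\xi^2+2it\xi\eta}\,\hat h(\eta+\xi),\qquad\eta>0,
\end{equation}
and it vanishes for $\xi\ge\xi_2$. Again by \eqref{G2},
\[
\partial_\xi\langle f_\xi,h_\xi\rangle=-\frac1{2\pi}\hat q(t,\xi)\overline{e^{it\xi^2}\hat h(\xi)}-2it\langle f_\xi,u_0h_\xi\rangle .
\]
We integrate from $\xi_0=T/2t\le\xi_1$ to $\xi_2$, and obtain
\begin{equation}\label{cook}
\langle q(t),e^{itD^2}h\rangle=\langle f_{\xi_0},h_{\xi_0}\rangle-2it\int_{\xi_0}^{\xi_2}\langle f_\xi,u_0h_\xi\rangle\,d\xi .
\end{equation}

\emph{The integral in \eqref{cook}.} Let $\tau=2t\xi\ge1$. We invert \eqref{hxi}, integrate by parts twice, and use $\tau\lesssim\xx\langle x+\tau\rangle$. This gives
\[
h_\xi(x)=\frac{ie^{it\xi^2}\hat h(\xi)}{2\pi(x+\tau+i)}+O\big(\langle x+\tau\rangle^{-2}\big)
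=\frac{ie^{it\xi^2}\hat h(\xi)}{2\pi\tau}+O\Big(\frac{\xx}{\tau\langle x+\tau\rangle}\Big).
\]
By the Cauchy--Schwarz inequality in $\tau$, the error contributes at most a multiple of
\[
\int_T^\infty\Big\|\frac{\xx u_0}{\langle x+\tau\rangle}\Big\|\frac{d\tau}\tau\lesssim T^{-1/2}.
\]
By \eqref{corr}, the contribution of the main term has modulus
\[
\big|\langle|q(t)|^2,e^{itD^2}D^{-1}h\rangle\big|\le\|q_0\|^2\|e^{itD^2}D^{-1}h\|_{L^\infty}\lesssim t^{-1/2}\lesssim T^{-1/2}.
\]

\emph{The boundary term in \eqref{cook}.} By \eqref{hxi}, $\|h_{\xi_0}-e^{iTD}h\|\lesssim T^2/t$. Let $v(\tau)=e^{i\tau L_0}q_0$. The group $e^{i\tau D}$ acts continuously on $\Dom G$, the operator $T_{u_0}$ is bounded there, and $L_0q_0\in\Dom G$. Hence $v$ is $C^1$ with values in $\Dom G$, and Lemma~\ref{l:comm} gives
\[
(\partial_\tau-iL_0)Gv=-v+\frac1{2\pi}I(v)q_0 .
\]
By \eqref{G2}, $|I(v)|^2\le4\pi\|v\|\|Gv\|$. It follows that $\|Gv(\tau)\|\lesssim1+\tau^2$. The function $v(2t\xi)$ solves $(\partial_\xi+iY)v=iGv$, so Duhamel's formula gives
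\[
\|f_{\xi_0}-v(T)\|\le\frac1{2t}\int_0^T\|Gv\|\,d\tau\lesssim\frac{T^3}t .
\]
This completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:scat}}
Since $u_0\in L^1$, the operators $|u_0|^{1/2}(D\pm i)^{-1}$ and $|u_0|^{1/2}(L_0\pm i)^{-1}$ are Hilbert--Schmidt. So the resolvents of $L_0$ and $D$ differ by a trace class operator. By the Kuroda--Birman theorem \cite[Theorem XI.9]{RS}, the strong limit
\[
W=\lim_{T\to\infty}e^{-iTL_0}e^{iTD}
\]
exists, and is unitary from $L^2_+$ onto the absolutely continuous subspace of $L_0$. It intertwines $D$ and $L_0$. We set $q_+=W^*q_0$ and $u_+=2\Re q_+$. By Proposition~\ref{p:Delta},
\begin{equation}\label{dens}
d\mu=\frac1{2\pi}|\hat q_+(\lambda)|^2d\lambda\qquad\text{on }[0,\infty).
\end{equation}

Letting $t\to\infty$ and then $T\to\infty$ in Lemma~\ref{l:weak}, we see that $e^{-itD^2}q(t)$ converges weakly to $q_+$. Each $s_j(t)$ is a translate of a fixed $L^2$ function, so it becomes orthogonal to any family which is bounded in $L^2$ and tends to zero in $L^\infty$. This applies to $e^{itD^2}h$, and so
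\[
e^{-itD^2}\Pi r(t)\rightharpoonup q_+ .
\]
By Theorem~\ref{t:main} it also applies to $\Pi r(t)$. Moreover, the solitons separate, and $\|s_j\|^2=\pi c_j=\mu(\{\lambda_j\})$. Hence
\[
\|\Pi r(t)\|^2\to\|q_0\|^2-\sum_j\mu(\{\lambda_j\})=\|q_+\|^2 .
\]
So the convergence is strong, and the identity for $\|u_+\|$ follows as well.

It remains to prove \eqref{lower}. Up to an error which tends to zero in $L^2$, the free wave $e^{itD^2}q_+$ equals
\[
(4\pi t)^{-1/2}e^{i\pi/4}e^{-ix^2/4t}\,\hat q_+(-x/2t).
\]
Let $\mathcal I\subset(0,\infty)$ be a bounded interval. By \eqref{dens} and the Riemann--Lebesgue lemma,
\[
\int_{-x/2t\in\mathcal I}r^2\,dx\to2\mu(\mathcal I).
\]
The region of integration has length $2t|\mathcal I|$. Hence
\[
\liminf_{t\to\infty}t\|r\|_{L^\infty}^2\ge\frac{\mu(\mathcal I)}{|\mathcal I|},
\]
and taking the supremum over $\mathcal I$ gives \eqref{lower}. \qed

\subsection{Proof of Theorem~\ref{t:small}}
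For small $\epsilon$, \eqref{bottom} places all the eigenvalues in $(-\frac12,0)$, which is contained in $(-\frac1{8\epsilon^2},0)$. So $N\le1$ by the proof of Proposition~\ref{p:disc}. The upper bounds in (a) and (b) are then those of Theorem~\ref{t:main}. Since $\|q_0\|^2\le\epsilon^2/2$, we also have
\[
\Delta(-1)\le M+\epsilon^2 .
\]

If $M\le-10\epsilon^2$, then \eqref{barrier} applies with $k_0=-1$, and so $N=0$. Conversely, if $N=0$ then \eqref{trace} gives $M<0$. So $M\ge0$ forces $N=1$.

Suppose now that $N=1$. On $[-1,\lambda_1)$, the function $\Delta$ increases from a value below $3\epsilon$ to $+\infty$. Where $\Delta\ge3\epsilon$, \eqref{neg} gives $(-1/\Delta)'\le1/|k|$. Integrating, we get $(3\epsilon)^{-1}\le\log(1/|\lambda_1|)$, which is the bound for $c_1$.

Finally we prove the lower bound. The function $w=-1/\Delta$ is holomorphic in the upper half-plane and near $\lambda_1$, and $w(\lambda_1)=0$. By \eqref{ric} and \eqref{E},
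\[
\Big|w'+\frac1{2\pi k}\Big|\le2\epsilon|w|^{3/2}(\Im k)^{-1/2}.
\]
We integrate along the half-circle $k=|\lambda_1|e^{i\theta}$, starting from $\theta=\pi$. A continuity argument gives $|w|\le1$ and
\[
w=\frac{i(\pi-\theta)}{2\pi}+O(\epsilon),\qquad0<\theta\le\pi .
\]
Hence $\Im\Delta\ge\frac32$ when $\theta$ and $\epsilon$ are small. On the other hand, by \eqref{dens},
\[
\Im\Delta(k)\le\frac{2\pi|\lambda_1|\Im k}{|k-\lambda_1|^2}+\frac12\|\hat u_+\|_{L^\infty}^2 ,
\]
and the first term on the right tends to zero with $\theta$. So $\|\hat u_+\|_{L^\infty}^2\ge3$. By \eqref{lower},
\[
\liminf_{t\to\infty}t\|r(t)\|_{L^\infty}^2\ge\frac3{2\pi}>\frac14 .\qquad\qed
\]

\begin{thebibliography}{99}

\bibitem{Ben} T.~B. Benjamin, \emph{Internal waves of permanent form in fluids of great depth}, J. Fluid Mech. 29 (1967).

\bibitem{BGGM} E. Blackstone, L. Gassot, P. G\'erard and P.~D. Miller, \emph{The Benjamin--Ono equation in the long-time limit: linearized self-similar universality}, preprint (2025).

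\bibitem{By} A. Byars, \emph{Dispersive decay for the modified Benjamin--Ono equation with small data}, arXiv:2611.17444.

\bibitem{CW} R.~R. Coifman and M.~V. Wickerhauser, \emph{The scattering transform for the Benjamin--Ono equation}, Inverse Problems 6 (1990).

\bibitem{FA} A.~S. Fokas and M.~J. Ablowitz, \emph{The inverse scattering transform for the Benjamin--Ono equation: a pivot to multidimensional problems}, Stud. Appl. Math. 68 (1983).

\bibitem{FP} G. Fonseca and G. Ponce, \emph{The IVP for the Benjamin--Ono equation in weighted Sobolev spaces}, J. Funct. Anal. 260 (2011).

\bibitem{GGM} L. Gassot, P. G\'erard and P.~D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, preprint (2026).

\bibitem{G} P. G\'erard, \emph{An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. 5 (2023).

\bibitem{IKT} M. Ifrim, H. Koch and D. Tataru, \emph{Dispersive decay of small data solutions for the KdV equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

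\bibitem{IS} M. Ifrim and J.-C. Saut, \emph{The lifespan of small data solutions for Intermediate Long Wave equation (ILW)}, Comm. Partial Differential Equations (2025).

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Well-posedness and dispersive decay of small data solutions for the Benjamin--Ono equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{IK} A.~D. Ionescu and C.~E. Kenig, \emph{Global well-posedness of the Benjamin--Ono equation in low-regularity spaces}, J. Amer. Math. Soc. 20 (2007).

\bibitem{Io} R.~J. I\'orio, \emph{On the Cauchy problem for the Benjamin--Ono equation}, Comm. Partial Differential Equations 11 (1986).

\bibitem{KM} D.~J. Kaup and Y. Matsuno, \emph{The inverse scattering transform for the Benjamin--Ono equation}, Stud. Appl. Math. 101 (1998).

\bibitem{KeM} C.~E. Kenig and Y. Martel, \emph{Asymptotic stability of solitons for the Benjamin--Ono equation}, Rev. Mat. Iberoam. 25 (2009).

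\bibitem{KLV} R. Killip, T. Laurens and M. Vi\c{s}an, \emph{Sharp well-posedness for the Benjamin--Ono equation}, Invent. Math. 236 (2024).

\bibitem{MP} C. Mu\~noz and G. Ponce, \emph{On the asymptotic behavior of solutions to the Benjamin--Ono equation}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{Ono} H. Ono, \emph{Algebraic solitary waves in stratified fluids}, J. Phys. Soc. Japan 39 (1975).

\bibitem{PT} H.-Y. Pan and S.-F. Tian, preprint on explicit $L^\infty$ error bounds in the soliton resolution for the Benjamin--Ono equation (2026).

\bibitem{PS} D.~E. Pelinovsky and C. Sulem, \emph{Bifurcations of new eigenvalues for the Benjamin--Ono equation}, J. Math. Phys. 39 (1998).

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.

\bibitem{Sun} R. Sun, \emph{Complete integrability of the Benjamin--Ono equation on the multi-soliton manifolds}, Comm. Math. Phys. 383 (2021).

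\bibitem{Tao} T. Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. 1 (2004).

\bibitem{Wu1} Y. Wu, \emph{Simplicity and finiteness of discrete spectrum of the Benjamin--Ono scattering operator}, SIAM J. Math. Anal. 48 (2016).

\bibitem{Wu2} Y. Wu, \emph{Jost solutions and the direct scattering problem of the Benjamin--Ono equation}, SIAM J. Math. Anal. 49 (2017).

\end{thebibliography}

\end{document}
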